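\documentclass[10pt]{amsart}
\usepackage[margin=3.3cm]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fc}{\mathfrak{c}}
\numberwithin{equation}{section}

\begin{document}

\title[Negative eigenvalues and spaces of metrics]{Negative eigenvalues of the Yamabe operator and the topology of spaces of metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the homotopy types of spaces of metrics defined by the number of negative eigenvalues of the Yamabe operator, on any closed connected manifold of dimension $n\geq 4$. For every $m\geq 1$, the metrics with at most $m$ nonpositive eigenvalues form a contractible space, and so do the metrics with at least $m$ negative eigenvalues. The metrics with exactly $m$ negative eigenvalues and trivial nullspace form a classifying space $BO(m-1)$. Thus, outside the case of positive scalar curvature, the answer does not depend on the manifold. This solves a problem of Canzani, Gover, Jakobson and Ponge, taken with strict inequalities, for the Yamabe operator in these dimensions. The proof rests on an $h$-principle: as far as the signs of the eigenvalues are concerned, one can subtract from a compact family of Yamabe operators any family of integral operators with nonnegative kernels by deforming the metrics.
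\end{abstract}

\maketitle

\section{Introduction}

A closed manifold of dimension $n\geq 3$ carries a metric of positive scalar curvature exactly when it carries a metric $g$ whose Yamabe operator
\[
P_g=\Delta_g+\frac{n-2}{4(n-1)}R_g
\]
is positive. This condition is very sensitive to topology. The space of metrics satisfying it may be empty or disconnected, and it often has nontrivial homotopy groups in infinitely many degrees (see, e.g., \cite{Hi,BER}). By contrast, Lohkamp~\cite{Lo1} proved that the metrics of negative scalar curvature always form a contractible space. Recently, Antonelli, Frenck and Hanke~\cite{AFH} considered the metrics for which $\gamma\Delta_g+R_g$ is positive. They showed that this space has the homotopy type of the space of positive scalar curvature metrics for $0<\gamma\leq \frac{4(n-1)}{n-2}$, and is contractible for larger $\gamma$. All these results concern the first eigenvalue.

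Much less is known about the higher eigenvalues $\lambda_j(P_g)$. Canzani, Gover, Jakobson and Ponge~\cite{CGJP} showed that their signs are conformal invariants. They also deduced from~\cite{Lo2} that the number of negative eigenvalues is unbounded on every manifold (see also El Sayed~\cite{ES}). Henry and Petean~\cite{HP} proved that this number takes every value above some threshold. Gover, Hassannezhad, Jakobson and Levitin~\cite{GHJL} proved that $P_g$ is invertible for an open dense set of metrics. Moreover, B\"ar and Dahl~\cite{BD} bounded the $\hat A$-genus by a count of small eigenvalues of $P_g$, which suggests that the higher eigenvalues might detect topology too.

In \cite[\S7]{CGJP} it was asked what the topology of the space of metrics with at most $m$ negative eigenvalues is, and in particular whether this space is connected (see also~\cite{CJKS}). The same section asks about the complement of the \emph{discriminant}, the set of metrics for which $P_g$ has a nontrivial nullspace.

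The purpose of this paper is to answer these questions on a closed connected manifold $M$ of dimension $n\geq 4$. Consider the open sets of metrics
\[
\cG_m=\{g;\ \lambda_m(P_g)<0\},\qquad \cG^m=\{g;\ \lambda_{m+1}(P_g)>0\},\qquad \cC_m=\cG_m\cap\cG^m .
\]
Our main result (Theorem~\ref{thm:main}) states that, for every $m\geq1$,
\[
\cG^m\ \text{and}\ \cG_m\ \text{are contractible},\qquad\text{and}\qquad \cC_m\simeq BO(m-1).
\]
The last equivalence classifies the vector bundle spanned by the eigenfunctions for $\lambda_2,\dots,\lambda_m$. Hence all the topology of the space $\cG^0$ of Yamabe-positive metrics dies as soon as one nonpositive eigenvalue is allowed. The complement of the discriminant is the disjoint union of $\cG^0$ and of the spaces $\cC_m$. So, outside $\cG^0$, the number of negative eigenvalues is a complete invariant of its components (Corollary~\ref{cor:chambers}). Furthermore, on any bundle with fibre $M$, the bundle of negative eigenspaces can be any vector bundle with a trivial summand (Corollary~\ref{cor:bundles}).

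The rank is $m-1$ rather than $m$ because the first eigenfunction is positive. The proof shows that there is no other constraint. We prove that the signs of the eigenvalues of $P_g-K$, where $K$ is any integral operator with nonnegative continuous kernel, are reproduced by a metric on $M$, and that this can be done in compact families (Theorem~\ref{thm:realization}). If $\phi>0$ is the first eigenfunction, then any continuous kernel becomes nonnegative after adding a large multiple of $\phi\otimes\phi$. So on $\phi^\perp$ the perturbation is unrestricted.

The operator $K$ is produced by attaching many thin handles to $M$. Nonlocal limits of this type are known for the Laplacian from the work of Boutet de Monvel and Khruslov~\cite{BK} and Khrabustovskyi~\cite{Kh}, in a regime related to the crushed ice problem~\cite{RT}. For the Yamabe operator, a handle from $p$ to $q$ contributes a negative multiple of $u(p)u(q)$ to the energy, much like the interaction energy of Brill and Lindquist~\cite{BL}. We then cancel the handles by surgery on circles. For a single metric, the effect of such surgeries on the spectrum was controlled in~\cite{BD}. Surgery in families was developed for positive scalar curvature by Chernysh~\cite{Ch} and Walsh~\cite{Wa}.

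Here we need more, namely to create each cancelled handle \emph{continuously} from the original metric, without ever changing the signs of the eigenvalues. This is achieved by a path of conformal structures on the sphere satisfying a uniform Hardy inequality (Proposition~\ref{prop:path}). We borrow the model $\bH^2\times S^{n-2}$ from Ammann, Dahl and Humbert~\cite{ADH}, and logarithmically slow changes of metric near a curve from Lee, Naber and Neumayer~\cite{LNN}.

We do not treat dimension $3$ or the higher order GJMS operators. Also, the space in \cite{CGJP} is defined by $\lambda_{m+1}\geq0$. By~\cite{GHJL} it differs from $\cG^m$ by a nowhere dense set of metrics, but we make no claim about these extra metrics.

Section~\ref{sec:setup} fixes the notation. In Section~\ref{sec:handles} we compute the effect of many handles, and in Section~\ref{sec:sphere} we construct the path on the sphere. These are combined in Section~\ref{sec:realization}. The main theorem is proved in Section~\ref{sec:topology}, and Section~\ref{sec:open} lists some remaining questions.

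\section{The Yamabe operator and its nonlocal perturbations}\label{sec:setup}

In all that follows, $M$ is a closed connected manifold of dimension $n\geq4$, and $\cG=\cG_0$ is the space of its metrics with the $C^\infty$-topology. Put $c_n=\frac{n-2}{4(n-1)}$ and
\[
E_g(u)=\int_M\left(|du|^2+c_nR_gu^2\right)dv_g .
\]
We have $E_{e^{2\Upsilon}g}(u)=E_g(e^{\frac{n-2}{2}\Upsilon}u)$. Therefore we regard $E$ as a quadratic form on conformal densities, and compute it in any convenient metric of the conformal class. A density supported in a region common to two conformal manifolds has the same energy in both. If $\chi_i$ are Lipschitz functions with $\sum\chi_i^2=1$, then
\begin{equation}\label{eq:IMS}
E(u)=\sum_iE(\chi_iu)-\int\sum_i|d\chi_i|^2u^2\,dv ,
\end{equation}
and the last integral is conformally invariant.

Fix a metric $g_0$ of volume $1$, with measure $dv_0$, and let $\|\cdot\|$ be its $H^1$-norm. By a \emph{kernel} we mean a continuous symmetric function on $M\times M$. Let $D$ be a closed disc, possibly a point. To a continuous family $(g_x,K_x)_{x\in D}$ of metrics and kernels we associate the forms
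\begin{equation}\label{eq:A}
A_x(u)=E_{g_x}(u)-\iint K_x(p,q)u(p)u(q)\,dv_0(p)\,dv_0(q).
\end{equation}
The eigenvalues of $A_x$ are those of the corresponding self-adjoint operator on $L^2(M,g_x)$. The \emph{annihilator} of functions $\psi_1,\dots,\psi_b$ is the space of $u\in H^1(M)$ such that $\int u\psi_i\,dv_0=0$ for all $i$.

\begin{lemma}\label{lem:margin}
Assume that each $A_x$ has at least $a$ negative eigenvalues and at most $b$ nonpositive eigenvalues. Then there are constants $c,\epsilon>0$, subspaces $W_x\subset H^1(M)$ of dimension $a$, and continuous functions $\psi_{1,x},\dots,\psi_{b,x}$ on $M$, such that
\begin{equation}\label{eq:margin}
A_x(u)\leq-2c\|u\|^2\quad\forall u\in W_x,\qquad A_x(u)+F_x^\zeta(u)\geq2c\|u\|^2\quad\forall u\in H^1(M).
\end{equation}
Here $F^\zeta_x(u)=\sum_i\left(\int u\zeta\psi_{i,x}\,dv_0\right)^2$, and $\zeta:M\to[0,1]$ is any continuous function equal to $1$ outside a set of measure at most $\epsilon$.

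If $b$ functions are given which depend continuously on $x$, and $A_x$ is positive definite on their annihilator, then we may take for the $\psi_{i,x}$ a constant multiple of them.
\end{lemma}

\begin{proof}
Fix $x$. Let $W_x$ be spanned by the first $a$ eigenfunctions. If the $\psi_i$ are not given, choose them so that their annihilator is the orthogonal complement of the first $b$ eigenfunctions.

We claim that $A_x+kF^1_x\geq k^{-1}\|\cdot\|^2$ for large $k$. Otherwise there are unit vectors $u_k$ violating this, and a weak limit $u$ of them lies in the annihilator and satisfies $A_x(u)\leq0$. Then $u=0$, so along a subsequence $u_k\to0$ in $L^2$ and $\liminf A_x(u_k)>0$. This is a contradiction.

Up to a change of constants, both inequalities persist under small changes of $A_x$ in norm and of the $\psi_i$ in $L^2$. Since $D$ is compact, the lemma follows.
\end{proof}

\section{Handles}\label{sec:handles}

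In this section we approximate $A_x$ by the energy of $M$ with many handles attached. We keep the assumptions and notation of Lemma~\ref{lem:margin}, and we assume $K_x\geq0$. All estimates are uniform in $x$, and $o(1)$ refers to $N\to\infty$.

\subsection{Placing the handles}

\begin{lemma}\label{lem:points}
There is $c_0>0$ with the following property. For every large $N$ there are points $p_1,q_1,\dots,p_N,q_N$ whose $g_0$-balls of radius $\delta=c_0N^{-1/n}$ are disjoint, and such that the uniform probability measure on the pairs $(p_j,q_j)$ converges weakly to $dv_0\otimes dv_0$.
\end{lemma}

\begin{proof}
Take finitely many disjoint open sets $U_\alpha$ of small diameter, with volumes $v_\alpha$ adding up to $1$. For small $\delta$, the set $U_\alpha$ contains at least $c_1v_\alpha\delta^{-n}$ disjoint balls of radius $\delta$, where $c_1>0$ depends only on $g_0$. Let $c_0^n=c_1/3$. Then for large $N$ there is room to put $(v_\alpha v_\beta+o(1))N$ pairs in each $U_\alpha\times U_\beta$. Now let the diameters tend to $0$ slowly as $N\to\infty$.
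\end{proof}

Set $r=\delta^{n/(n-1)}$, so that
\begin{equation}\label{eq:regime}
Nr^n\longrightarrow0,\qquad Nr^{n-2}\longrightarrow\infty .
\end{equation}
At each of the $2N$ points let $\xi$ be the normal coordinates of $g_x$ obtained by orthonormalizing a fixed frame. Using a cut-off function of $|\xi|/r$, interpolate linearly between $|d\xi|^2$ on $|\xi|\leq3r$ and $g_x$ on $|\xi|\geq4r$, and call the resulting metric $g'_x$.

Every metric $g$ on the segment from $g_x$ to $g'_x$ has uniformly bounded scalar curvature and is $O(r^2)$-close to $g_x$ in $C^0$. It equals $g_x$ outside a set of measure $O(Nr^n)$. The H\"older and Sobolev inequalities then give
\begin{equation}\label{eq:flatten}
|E_g(u)-E_{g_x}(u)|\leq o(1)\|u\|^2 .
\end{equation}

Let $h_x$ be a metric on the complement of the $2N$ points which is conformal to $g'_x$ and depends continuously on $x$, with $h_x=|\xi|^{-2}|d\xi|^2$ on $|\xi|\leq2r$ and $h_x=g'_x$ away from the balls $|\xi|<3r$. Each punctured ball $0<|\xi|\leq r$ is then a half-cylinder $[0,\infty)\times S^{n-1}$.

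Given $\ell=(\ell_1,\dots,\ell_N)\in[1,\infty]^N$, replace the half-cylinders at $p_j$ and $q_j$ by one \emph{neck} $[0,\ell_j]\times S^{n-1}$, attached by arbitrary isometries. If $\ell_j=\infty$, we keep the two half-cylinders and call their union the neck. Denote the resulting manifold by $M_\ell$, its metric again by $h_x$, and its $H^1$-norm by $\|\cdot\|_\ell$. When all $\ell_j$ are infinite, $H^1(M_\ell)$ is the space of $H^1$-densities on $M$, by Hardy's inequality and because points have zero capacity. Finally, set
\[
\kappa(l)=2(n-2)|S^{n-1}|\,r^{n-2}e^{-\frac{n-2}{2}l},\qquad l\in[1,\infty].
\]
We call $\ell$ \emph{admissible} for $x$ if $|N\kappa(\ell_j)-K_x(p_j,q_j)|\leq1/N$ for all $j$.

\subsection{The energy of the handles}

Let $u\in H^1(M)$, regarded as a density by means of $g'_x$, and consider its boundary values on the spheres $|\xi|=r$. Let $d_\ell(u)$ be the least energy of an extension of these values to the necks, minus the least energy of an extension to the half-cylinders.

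\begin{lemma}\label{lem:interaction}
Uniformly over all admissible $\ell$, we have
\[
\left|d_\ell(u)+\iint K_x(p,q)u(p)u(q)\,dv_0(p)\,dv_0(q)\right|\leq o(1)\|u\|^2 .
\]
\end{lemma}

\begin{proof}
On the cylinder, a spherical harmonic component of degree $k$ has energy $\int(|v'|^2+\mu_k^2|v|^2)$, where $\mu_k=k+\frac{n-2}{2}$. For boundary values $v_\pm$ of degree $k$, the least energy on a neck of length $l$ exceeds that on two half-cylinders by
\[
\mu_k(\coth\mu_kl-1)\left(|v_+|^2+|v_-|^2\right)-\frac{2\mu_k}{\sinh\mu_kl}\langle v_+,v_-\rangle .
\]
Since $l\geq 1$ and $2\mu_0\geq\mu_0+1$, the sum over $k$ equals $-4\mu_0e^{-\mu_0l}\langle v_+^0,v_-^0\rangle$, where $v^0_\pm$ are the components of degree $0$, up to an error $O(e^{-(\mu_0+1)l})(\|v_+\|_{L^2}^2+\|v_-\|_{L^2}^2)$. In our case $v_\pm$ are the restrictions of $r^{\mu_0}u$. Let a bar denote the mean over the sphere $|\xi|=r$ about a given point. Then
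\begin{equation}\label{eq:d}
d_\ell(u)=-\sum_j\kappa(\ell_j)\Big(\bar u(p_j)\bar u(q_j)+O(e^{-\ell_j})\big(\overline{u^2}(p_j)+\overline{u^2}(q_j)\big)\Big).
\end{equation}

For a unit vector $\omega$ and $\rho>r$, the Cauchy--Schwarz inequality gives
\[
|u(r\omega)-u(\rho\omega)|^2\leq\frac{r^{2-n}}{n-2}\int_r^\rho|\partial_\varsigma u(\varsigma\omega)|^2\varsigma^{n-1}\,d\varsigma .
\]
Average this over $\omega$ and over $\rho\in[c'\delta,2c'\delta]$, where $c'>0$ is a constant so small that the balls $|\xi|\leq 2c'\delta$ are disjoint. Summing over the points we get
\begin{equation}\label{eq:trace}
\frac1N\sum_j\big(\overline{u^2}(p_j)+\overline{u^2}(q_j)\big)\leq C\|u\|_{L^2}^2+\frac{C}{Nr^{n-2}}\|u\|^2 .
\end{equation}
Admissibility gives $N\kappa(\ell_j)\leq C$, so $\min_j\ell_j\to\infty$ by~\eqref{eq:regime}. Thus \eqref{eq:d} and \eqref{eq:trace} show that
\[
d_\ell(u)=-B_{N,x}(u)+o(1)\|u\|^2,\qquad B_{N,x}(u):=\frac1N\sum_jK_x(p_j,q_j)\bar u(p_j)\bar u(q_j).
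\]

It remains to show that $B_{N,x}$ converges to the double integral, uniformly in $x$ and on the unit ball of $H^1(M)$. Let $x_N\in D$ and $\|u_N\|\leq1$. After passing to a subsequence, $x_N\to x$ and $u_N\to u$ in $L^2$. Choose a smooth $f$ with $\|u-f\|_{L^2}<\eta<1$. By \eqref{eq:trace}, applied to $u_N\pm f$, and by \eqref{eq:regime},
\[
\limsup|B_{N,x_N}(u_N)-B_{N,x_N}(f)|\leq C\eta .
\]
By Lemma~\ref{lem:points}, $B_{N,x_N}(f)$ converges to $\iint K_x(p,q)f(p)f(q)$. As $\eta$ is arbitrary, the lemma follows.
\end{proof}

If $\zeta$ vanishes on the balls $|\xi|\leq r$, then $F^\zeta_x(v)$ makes sense for a density $v$ on $M_\ell$. To evaluate it we write $v$ as a function by means of $g'_x$.

\begin{proposition}\label{prop:handles}
For every large $N$ there is $c_N'>0$ such that the following holds for all $x\in D$, all admissible $\ell$, and all $\zeta$ as in Lemma~\ref{lem:margin} which vanish on the balls $|\xi|\leq r$.
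\begin{enumerate}
\item $E(v)+F_x^\zeta(v)\geq c'_N\|v\|_\ell^2$ for all $v\in H^1(M_\ell)$.
\item $E(v)\leq-c'_N\|v\|_\ell^2$ on some $a$-dimensional subspace of $H^1(M_\ell)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Given $v$, let $u\in H^1(M)$ agree with $v$ outside the balls and minimize the energy inside them. Then $E(v)\geq E_{g'_x}(u)+d_\ell(u)$. By \eqref{eq:margin}, \eqref{eq:flatten} and Lemma~\ref{lem:interaction}, for large $N$ we get
\[
E(v)+F^\zeta_x(v)\geq c\|u\|^2 .
\]
The part of $M_\ell$ outside the necks contributes at most $C_N\|u\|^2$ to $\|v\|_\ell^2$, and at most this much in absolute value to $E(v)$. On the necks the energy is equivalent to the square of the $H^1$-norm, uniformly in $\ell$. Hence $\|v\|_\ell^2\leq C(E(v)+F_x^\zeta(v))+C_N\|u\|^2$, and (1) follows.

Given $u\in W_x$, let $v$ agree with $u$ outside the necks and minimize the energy on them. Then $v$ depends linearly on $u$, and $\|v\|_\ell\leq C_N\|u\|$. Moreover, $E(v)\leq E_{g'_x}(u)+d_\ell(u)\leq-c\|u\|^2$ for large $N$. This proves (2).
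\end{proof}

\section{A path of conformal structures on the sphere}\label{sec:sphere}

In this section we deform the round sphere into $S^1\times S^{n-1}$ with a surgery performed along a circle. A large region stays conformally fixed during the deformation.

We view $S^n$ as the cylinder $\R\times S^{n-1}$ with two points $t=\pm\infty$ added. Write the cylindrical metric as $g_Z=dt^2+d\vartheta^2+\sin^2\vartheta\,g_{S^{n-2}}$, and put $s=\log\tan(\vartheta/2)\in[-\infty,\infty]$. Then $\cosh s=1/\sin\vartheta$, and
\[
\hat g:=\cosh^2s\ g_Z=ds^2+\cosh^2s\ dt^2+g_{S^{n-2}}
\]
is the product metric of $\bH^2\times S^{n-2}$. The isometries of $\bH^2$ extend to conformal maps of $S^n$. Let $\Gamma$ be the closed arc $\{s=-\infty\}\cup\{t=\pm\infty\}$. For $\Lambda\geq1$ we define compact subsets of $S^n\setminus\Gamma$ by
\[
O_\Lambda=\{|t|\leq\Lambda,\ s\geq-\Lambda\},\qquad O'_\Lambda=\{|t|\leq1,\ s\geq-\Lambda\}.
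\]
Finally, let $Z_l=(\R/(2+l)\Z)\times S^{n-1}$, with the induced metrics $g_Z$ and $\hat g$. It is obtained by attaching a neck of length $l$ to $[-1,1]\times S^{n-1}$.

\subsection{A uniform Hardy inequality}

A \emph{profile} is a smooth function $f$ on $[0,\infty)$ such that
\begin{itemize}
\item $f(\sigma)=\sinh\sigma$ on $[0,1]$;
\item $|f'|\leq\frac32f$ on $[1,\infty)$;
\item $f(\sigma)=Ae^\sigma+Be^{-\sigma}$ for large $\sigma$, with $A>0$.
\end{itemize}
The profiles form a convex set, which contains $\sinh$ because $\coth1<\frac32$.

Let $\Sigma_f$ be the plane with the metric $d\sigma^2+f^2d\theta^2$, and let $\hat g_f$ be the product metric on $\Sigma_f\times S^{n-2}$. In the coordinate $y=e^{-\sigma}\omega$, $\omega\in S^{n-2}$, we have
\[
e^{-2\sigma}\hat g_f=|dy|^2+(A+B|y|^2)^2d\theta^2
\]
for small $y$. Adding the circle $y=0$ therefore gives a closed conformal manifold $X_f$. Its underlying smooth manifold does not depend on $f$, and $X_{\sinh}$ is the round sphere.

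\begin{lemma}\label{lem:hardy}
For every profile $f$ and every $H^1$-density $v$ on $X_f$, written as a function by means of $\hat g_f$, we have $E(v)\geq\frac1{12}\int v^2\,dv_{\hat g_f}$.
\end{lemma}

\begin{proof}
The added circle has zero capacity, so we may assume that $v$ is smooth and vanishes near it. Put $w=\min(f'/f,\frac32)$, so that $|w|\leq\frac32$. The function $wf-f'$ equals $\min(0,\frac32\sinh\sigma-\cosh\sigma)$ on $[0,1]$ and vanishes on $[1,\infty)$. It is thus nondecreasing, that is, $(wf)'\geq f''$. Expanding $\int(\partial_\sigma v+2c_nwv)^2f\,d\sigma\geq0$ and integrating by parts gives
\[
\int(\partial_\sigma v)^2f\,d\sigma\geq\int\Big(2c_n\frac{f''}{f}-9c_n^2\Big)v^2f\,d\sigma .
\]
The scalar curvature of $\hat g_f$ is $(n-2)(n-3)-2f''/f$. Hence the inequality holds with the constant
\[
c_n(n-2)(n-3)-9c_n^2=c_n(n-2)\Big(n-3-\frac{9}{4(n-1)}\Big),
\]
which is at least $\frac1{12}$ for $n\geq4$.
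\end{proof}

\subsection{The path}

\begin{proposition}\label{prop:path}
Let $\Lambda\geq1$. For every large $L$ there is a continuous path $(\fc_z)_{0\leq z\leq2}$ of conformal structures on $S^n$ with the following properties.
\begin{enumerate}
\item The structure $\fc_0$ is the standard one. Each $(S^n,\fc_z)$ is isomorphic to some $X_f$; let $\hat g_z$ correspond to $\hat g_f$.
\item For $z\leq1$, the structure $\fc_z$ is standard on $O_\Lambda$, and $\hat g_z=\hat g$ there.
\item Let $l(z)$ decrease linearly from $L$ to $1$ as $z$ runs through $[1,2]$. For these $z$, the inclusion of $O'_\Lambda$ in $S^n$ extends to an embedding of the region $\{s\geq-\Lambda\}$ of $Z_{l(z)}$ which pulls $\hat g_z$ back to $\hat g$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\alpha\geq0$, let $T_\alpha$ be the translation of $\bH^2$ by distance $\alpha$ along the geodesic $t=0$, towards the ideal point $o=(t=0,s=+\infty)$. The arc $\Gamma$ contains the repelling fixed point and does not contain $o$, so $T_\alpha^{-1}(\Gamma)\subset\Gamma$. Thus the sets $T_\alpha(O_\Lambda)$ avoid $\Gamma$, and they shrink to $o$ as $\alpha\to\infty$. Therefore they all lie in the interior of $O_{\Lambda'}$ for some $\Lambda'>\Lambda$. Let $L>2\Lambda'$.

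For $\sigma_0$ large, there are profiles $f_l$, depending smoothly on $l\in[1,L]$, such that
\[
f_l(\sigma)=\frac{2+l}{2\pi}\cosh(\sigma-\sigma_0)\qquad\text{for }\sigma\geq\sigma_0-\Lambda' .
\]
Indeed, we only have to join two prescribed germs of $\log f$ by a function of slope less than $\frac32$ in absolute value, over an interval that is as long as we please. Setting $s=\sigma-\sigma_0$ and $t=\frac{2+l}{2\pi}\theta$ identifies the region $\{\sigma\geq\sigma_0-\Lambda'\}$ of $X_{f_l}$ with the region $\{s\geq-\Lambda'\}$ of $Z_l$. Let $\iota_l:O_{\Lambda'}\to X_{f_l}$ be the induced map. It is injective near $O'_\Lambda$ for all $l$, and on all of $O_{\Lambda'}$ for $l=L$.

Next, put $f^\tau=(1-\tau)\sinh+\tau f_L$ for $\tau\in[0,1]$. All the surfaces $\Sigma_{f^\tau}$ have curvature $-1$ where $\sigma\geq\sigma_0-\Lambda'$. Take $s_1$ large. Let $H\subset\bH^2$ be the half-plane which contains $o$ in its closure and is bounded by the geodesic orthogonal to $t=0$ at $s=s_1$.

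A geodesic of $\Sigma_{f^\tau}$ leaving the point $(\sigma,\theta)=(\sigma_0+s_1,0)$ with $\dot\sigma\geq0$ stays in $\sigma\geq\sigma_0+s_1$. By Clairaut's relation, $\theta$ varies along it by $O(e^{-s_1})$. Hence the exponential maps at this point and at $(t,s)=(0,s_1)$ define an isometric embedding $H\to\Sigma_{f^\tau}$. Its product with the identity of $S^{n-2}$ extends to a conformal embedding $\jmath_\tau$ of a small round ball about $o$ into $X_{f^\tau}$. This embedding depends smoothly on $\tau$, being a local inverse of a developing map of the conformally flat end. Moreover, $\jmath_1$ is a restriction of $\iota_L$, and $\jmath_0$ extends to a conformal diffeomorphism $S^n\to X_{\sinh}$.

Choose $\alpha_1$ so that $T_{\alpha_1}(O_\Lambda)$ lies in the interior of this ball. Now run through the following pairs of a manifold and an embedding, the first two families for $z\in[0,1]$ and the third for $z\in[1,2]$:
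\begin{align*}
&(X_{f^\tau},\ \jmath_\tau\circ T_{\alpha_1}), &&\tau\text{ from }0\text{ to }1;\\
&(X_{f_L},\ \iota_L\circ T_\alpha), &&\alpha\text{ from }\alpha_1\text{ to }0;\\
&(X_{f_l},\ \iota_l), &&l\text{ from }L\text{ to }1.
\end{align*}
The embeddings are defined near $O_\Lambda$ in the first two families and near $O'_\Lambda$ in the third, and they pull the product metric back to $\hat g$. The initial one extends to a conformal diffeomorphism. By the isotopy extension theorem \cite[Ch.~8, \S1]{Hir}, it can be continued to a path of diffeomorphisms from $S^n$ to the manifolds $X_f$ which agree with the given embeddings near these compact sets. The pulled back conformal structures have the required properties.
\end{proof}

\section{Realization of nonlocal perturbations}\label{sec:realization}

We now realize the forms \eqref{eq:A} by metrics on $M$ itself. Put
\[
D'=(D\times\{1\})\cup(\partial D\times[0,1]).
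\]
This is a disc with boundary $\partial D\times\{0\}$. For $y\in D'$ we write $x$ for its first component.

\begin{theorem}\label{thm:realization}
Let $(g_x,K_x)_{x\in D}$ be a continuous family of metrics and nonnegative kernels, with $K_x=0$ for $x\in\partial D$. Assume that each $A_x$ has at least $a$ negative eigenvalues and at most $b$ nonpositive eigenvalues. Then there is a continuous map
\[
D'\ni y\longmapsto\tilde g_y\in\cG_a\cap\cG^b,\qquad\text{with }\ \tilde g_{(x,0)}=g_x\ \text{ for }x\in\partial D .
\]
Suppose in addition that $\psi_{1,x},\dots,\psi_{b,x}\in C^0(M)$ depend continuously on $x$, and that $A_x$ is positive definite on their annihilator. Then we can arrange that $E_{\tilde g_y}$ is positive definite on the annihilator of the functions $\zeta_y\psi_{i,x}$, for some continuous family $\zeta_y\in C^0(M,[0,1])$ with $\zeta_{(x,0)}=1$.
\end{theorem}

\begin{proof}
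Apply Lemma~\ref{lem:margin}. Fix $N$ so large that Proposition~\ref{prop:handles} holds and that the right-hand side of \eqref{eq:flatten} is at most $c\|u\|^2$. We also require that the balls $|\xi|\leq2r$ have total measure less than $\epsilon/2$, and that $N\kappa(1)>1+\sup_x\max K_x$. The constants below may depend on $N$, but not on $x$, $\ell$, or the parameters $\Lambda$, $\tau$, $L$ introduced later.

\smallskip
\emph{Step 1: dumbbells.} Let $U\subset S^n$ be the union of the two balls $\{\pm t\geq\frac13\}$ and of the tube $\{s\leq-s_0\}$. Fix $x_0\in D$. Join the sphere $|\xi|=e^{2/3}r$ about $p_j$ to the one about $q_j$ by an arc leaving them radially. We can take the arcs disjoint from one another and from the other such balls.

Thicken the arcs, composing the normal coordinates with fixed orthogonal maps if necessary. For $s_0$ large this gives disjoint embeddings $\Phi_j:U\to M$ which are given on the two balls by $\xi=re^{1-|t|}\omega$, $\omega\in S^{n-1}$.

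The restriction map from $\operatorname{Diff}(M)$ to the embeddings of a finite union of balls is a fibration~\cite{Pa1}, and $D$ is contractible. So there is a continuous family of diffeomorphisms $\Psi_x$ of $M$ carrying the normal coordinates of $g_{x_0}$ on the balls $|\xi|\leq2r$ to those of $g_x$. We call the image of $\Psi_x\circ\Phi_j$ the $j$-th \emph{dumbbell}, and use this map as coordinates on it. Then $h_x=g_Z$ where $|t|\geq\frac13$, and on the rest of $U$ the $h_x$ form a compact set of smooth metrics. After enlarging $s_0$, we can find functions $\zeta_x$ as in Lemma~\ref{lem:margin} which depend continuously on $x$ and vanish on the dumbbells.

We only use vectors $\ell$ whose entries are all infinite or all finite. In the finite case we attach the necks so that the $j$-th dumbbell becomes the subset
\[
\{s\leq-s_0\}\cup\{\tfrac13\leq t\leq\ell_j+\tfrac53\}
\]
of $Z_{\ell_j}$. In both cases let $U_\ell\subset M_\ell$ be the union of the resulting regions. Their slices $t=\mathrm{const}$ are spheres or fixed spherical caps of dimension $n-1\geq3$. Hardy's inequality on these slices gives
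\begin{equation}\label{eq:slice}
\int_{U_\ell}v^2\cosh^2s\ dv_{g_Z}\leq C\int_{U_\ell}\left(|dv|^2_{g_Z}+v^2\right)dv_{g_Z}.
\end{equation}
On $U_\ell$ define $\varrho=\max(-s,|t|)$ in the infinite case and $\varrho=-s$ in the finite case, and put $\varrho=-\infty$ outside $U_\ell$. Note that $|d\varrho|_{g_Z}\leq\cosh s$ on $U_\ell$.

\smallskip
\emph{Step 2: straightening the tubes.} Let $\Lambda>s_0+1$ be large. Fix a smooth $\beta:\R\to[0,1]$ with $\beta=0$ on $(-\infty,2]$ and $\beta=1$ on $[3,\infty)$. For $\tau\in[0,1]$ set
\[
h_{x,\tau}=h_x+\tau\beta(-s/\Lambda)(g_Z-h_x)\quad\text{on }U_\ell,
\]
and $h_{x,\tau}=h_x$ elsewhere. This changes $h_x$ only where $|t|\leq\frac13$ and $s\leq-2\Lambda$. Moreover, $h_{x,1}=g_Z$ where $|t|\geq\frac13$ or $s\leq-3\Lambda$.

We claim that there is $c_1>0$ such that, for large $\Lambda$ and all $v\in H^1(M_\ell)$ supported in $\{\varrho\geq\Lambda\}$,
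\begin{equation}\label{eq:middle}
E_{h_{x,\tau}}(v)\geq c_1\int v^2\cosh^2s\ dv_{g_Z}.
\end{equation}
Indeed, $h_{x,\tau}$ is uniformly equivalent to $g_Z$ on $U_\ell$, and its scalar curvature is $(n-1)(n-2)$ where $|t|\geq\frac13$. On the rest of the support of $v$ we have $s\leq-\Lambda$, and hence $1\leq\Lambda^{-1}\cosh^2s$. There the derivatives of $\beta(-s/\Lambda)$ of order $i=1,2$ are $O(\Lambda^{-1}\cosh^is)$, so the scalar curvature is $O(\Lambda^{-1}\cosh^2s)$. Therefore
\[
E_{h_{x,\tau}}(v)\geq C^{-1}\int\left(|dv|_{g_Z}^2+v^2\right)dv_{g_Z}-C\Lambda^{-1}\int v^2\cosh^2s\ dv_{g_Z},
\]
and \eqref{eq:middle} follows from \eqref{eq:slice}.

\smallskip
\emph{Step 3: the metrics.} Apply Proposition~\ref{prop:path} with $4\Lambda$ in place of $\Lambda$, taking $L$ so large that $\kappa(L)\leq N^{-2}$. The structure $\fc_z$ is standard on $O'_{4\Lambda}$, and $[h_{x,1}]$ is standard on a neighbourhood in $U$ of the closure of $S^n\setminus O'_{4\Lambda}$. So we may \emph{insert} $\fc_z$ in a dumbbell, that is, replace $[h_{x,1}]$ by $\fc_z$ on $S^n\setminus O'_{4\Lambda}\subset U$. The result is a smooth conformal structure on $M$.

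Over $\partial D\times[0,1]$ we go through three stages.
\begin{itemize}
\item[(I)] Move linearly from $(g_x,1)$ to $(g'_x,\zeta_x)$.
\item[(II)] Follow the conformal structures $[h_{x,\tau}]$ on $M$, for $\tau\in[0,1]$.
\item[(III)] Insert $\fc_z$ in every dumbbell, for $z\in[0,1]$.
\end{itemize}
Over $D\times\{1\}$, define $\ell_j(x)\in[1,L]$ by
\[
\kappa(\ell_j(x))=\max\left\{N^{-1}K_x(p_j,q_j),\ \kappa(L)\right\},
\]
and proceed as follows.
\begin{itemize}
\item[(IV)] Insert $\fc_z$ in the $j$-th dumbbell, where $z\in[1,2]$ is given by $l(z)=\ell_j(x)$.
\end{itemize}
For $x\in\partial D$ we have $\ell_j(x)=L$, so (IV) agrees with the end of (III). In (II)--(IV) we put $\zeta_y=\zeta_x$, and we let $\tilde g_y$ be the metric in the given conformal class with the same volume form as $g'_x$. It equals $g'_x$ outside the dumbbells. We have thus defined a continuous family on $D'$.

By the min-max principle, it remains to prove that $E_{\tilde g_y}+F_x^{\zeta_y}$ is positive definite and that $E_{\tilde g_y}$ is negative definite on an $a$-dimensional subspace. In stage (I) we have $A_x=E_{g_x}$, and both facts follow from \eqref{eq:margin} and \eqref{eq:flatten}.

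\smallskip
\emph{Step 4: the signs of the eigenvalues.} Let $\ell=(\infty,\dots,\infty)$ in (II) and (III), and $\ell=(\ell_j(x))_j$ in (IV). In each case $\ell$ is admissible for $x$. In (III) and (IV) put $\tau=1$. By Proposition~\ref{prop:path}, the region $\{\varrho\leq4\Lambda\}$ of $(M_\ell,h_{x,\tau})$ is conformally embedded in $(M,\tilde g_y)$. On this region we write densities as functions by means of $h_{x,\tau}$.

Choose Lipschitz functions $\chi_0,\chi_1,\chi_2$ of $\varrho/\Lambda$, with $\sum\chi_i^2=1$, supported respectively in
\[
\{\varrho\leq2\Lambda\},\qquad\{\Lambda\leq\varrho\leq4\Lambda\},\qquad\{\varrho\geq3\Lambda\}.
\]
They are also defined on $(M,\tilde g_y)$, with $\chi_2=1$ outside the embedded region. Put
\[
I(v)=\int_{\{\Lambda\leq\varrho\leq4\Lambda\}}v^2\cosh^2s\ dv_{g_Z}.
\]
On either manifold, the last integral in \eqref{eq:IMS} is at most $C\Lambda^{-2}I(u)=C\Lambda^{-2}\sum_iI(\chi_iu)$. Write $F=F_x^{\zeta_x}$. As $\zeta_x$ vanishes on the dumbbells, $F(u)=F(\chi_0u)$. So on $(M,\tilde g_y)$ we have
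\begin{equation}\label{eq:three}
(E+F)(u)\geq(E+F)(\chi_0u)+E(\chi_1u)+E(\chi_2u)-C\Lambda^{-2}\sum_iI(\chi_iu).
\end{equation}

Each of the first three terms on the right is at least $c_2I(\chi_iu)$, for a fixed $c_2>0$, and is positive unless $\chi_iu=0$. We check this term by term.
\begin{itemize}
\item The density $\chi_0u$ lives on $(M_\ell,h_x)$, so Proposition~\ref{prop:handles}(1) and \eqref{eq:slice} apply.
\item For $\chi_1u$, and in stage (II) for $\chi_2u$ as well, we use \eqref{eq:middle}.
\item In (III) and (IV), the part of $\chi_2u$ in each dumbbell lives on some $(S^n,\fc_z)$, so Lemma~\ref{lem:hardy} applies. Where $3\Lambda\leq\varrho\leq4\Lambda$ we have $h_{x,1}=g_Z$ and $\hat g_z=\cosh^2s\ g_Z$. Hence the integral in that lemma is at least the contribution of this dumbbell to $I(\chi_2u)$.
\end{itemize}
Thus, once $C\Lambda^{-2}<c_2$, the inequality \eqref{eq:three} shows that $E+F$ is positive definite.

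Finally, let $v\neq0$ lie in the subspace given by Proposition~\ref{prop:handles}(2). Apply \eqref{eq:IMS} on $(M_\ell,h_x)$. The energies of $\chi_1v$ and $\chi_2v$ are nonnegative by \eqref{eq:middle} with $\tau=0$. Using \eqref{eq:slice} we obtain
\[
E(\chi_0v)\leq E(v)+C\Lambda^{-2}\|v\|_\ell^2\leq(C\Lambda^{-2}-c'_N)\|v\|_\ell^2<0
\]
for large $\Lambda$. The densities $\chi_0v$ therefore form an $a$-dimensional space. They live on $(M,\tilde g_y)$ too, with the same energy. This finishes the proof.
\end{proof}

\section{The topology of the spaces of metrics}\label{sec:topology}

Since $M$ is connected, $\lambda_1(P_g)$ is simple and has a positive eigenfunction $\phi_g$ of unit $L^2$-norm, which depends continuously on $g$. For $g\in\cC_m$, let $V_g$ be the span of the eigenfunctions for $\lambda_2,\dots,\lambda_m$. These eigenvalues are separated from the rest of the spectrum, so the $V_g$ form a Euclidean vector bundle $V$ of rank $m-1$ over $\cC_m$. Let $\cF_m$ be its bundle of orthonormal frames.

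\begin{theorem}\label{thm:main}
Let $M$ be a closed connected manifold of dimension $n\geq4$, and let $m\geq1$.
\begin{enumerate}
\item The spaces $\cG^m$ and $\cG_m$ are contractible.
\item The space $\cF_m$ is weakly contractible, and the classifying map $\cC_m\to BO(m-1)$ of $V$ is a homotopy equivalence.
\end{enumerate}
\end{theorem}

\begin{proof}
Open subsets of a Fr\'echet space have the homotopy type of CW complexes~\cite{Pa2}, and a principal $O(m-1)$-bundle with weakly contractible total space is universal. So it suffices to show that every map from $\partial D$ to $\cG^m$, $\cG_m$ or $\cF_m$ extends to a disc. Here $D$ is the unit disc of any dimension. The case where $D$ is a point gives nonemptiness.

Using the convexity of $\cG$, extend the given metrics to a family $(g_x)_{x\in D}$ that is radially constant on the collar $|x|\geq\frac12$. Let $\eta:D\to[0,1]$ be continuous, with $\eta=1$ for $|x|\leq\frac12$ and $\eta=0$ on $\partial D$. Write $P=P_{g_x}$ and $\phi=\phi_{g_x}$. The heat operator $e^{-P}$ has a positive continuous kernel, which depends continuously on $x$. We describe $K_x$ as an operator on $L^2(M,g_x)$; passing to $dv_0$ multiplies its kernel by a positive function. We shall use that
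\begin{equation}\label{eq:elementary}
\lambda+e^{-\lambda}>0\qquad\forall\lambda\in\R .
\end{equation}

\emph{The space $\cG^m$.} Take $K_x=\eta(x)\left(T\,\phi\otimes\phi-e^{-P}\right)$. Since $\phi$ has a uniform positive lower bound, this kernel is nonnegative for a large constant $T$. On $\phi^\perp$ the eigenvalues of $P-K_x$ are $\lambda_i+\eta e^{-\lambda_i}$, $i\geq2$. On the collar they are positive for $i>m$, and elsewhere they are all positive by \eqref{eq:elementary}. Hence $A_x$ has at most $m$ nonpositive eigenvalues. Theorem~\ref{thm:realization}, with $a=0$ and $b=m$, gives the extension.

\emph{The space $\cG_m$.} Take $K_x=\eta(x)Te^{-P}$. The eigenvalues of $P-K_x$ are $\lambda_i-\eta Te^{-\lambda_i}$. For large $T$ the first $m$ of them are negative for all $x$. Apply Theorem~\ref{thm:realization} with $a=m$ and $b$ large.

\emph{The space $\cF_m$.} On the collar we are now also given an orthonormal frame $e_2,\dots,e_m$ of $V_{g_x}$. The functions $e_i/\phi$ are linearly independent modulo constants. The space of linearly independent $(m-1)$-tuples in the infinite-dimensional space $C^\infty(M)/\R$ is weakly contractible. So, after orthonormalizing, we can extend the $e_i$ over $D$ in such a way that $e_1:=\phi,e_2,\dots,e_m$ are orthonormal in $L^2(M,g_x)$. Take
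\[
K_x=\eta(x)\Big(T\,\phi\otimes\phi+T'\sum_{i=2}^me_i\otimes e_i-e^{-P}\Big),
\]
where we first choose $T'$ large, and then $T\geq T'$ so large that the kernel is nonnegative.

On the orthogonal complement of $e_1,\dots,e_m$, the form $A_x$ is that of $P+\eta e^{-P}$. It is positive definite there: on the collar because $P$ is, and elsewhere by \eqref{eq:elementary}. On the span of $e_1,\dots,e_m$, the form $A_x$ is at most that of $P+\eta(e^{-P}-T')$. This is negative definite for large $T'$, because on the collar $P$ is negative definite on this span, and elsewhere $\eta=1$.

Thus Theorem~\ref{thm:realization} applies with $a=b=m$ and $\psi_{i,x}\,dv_0=e_i\,dv_{g_x}$. It gives metrics $\tilde g_y\in\cC_m$, $y\in D'$, and a continuous family of functionals
\[
\varphi_{i,y}(u)=\int u\,\zeta_y\,e_i\,dv_{g_x},\qquad 1\leq i\leq m,
\]
on whose common kernel $E_{\tilde g_y}$ is positive definite. These functionals therefore form a basis of the dual of the negative eigenspace $\R\phi_{\tilde g_y}\oplus V_{\tilde g_y}$. Let $w_1,\dots,w_m$ be the dual basis.

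The function $\zeta_ye_1$ is nonnegative and not identically zero, so $\varphi_{1,y}(\phi_{\tilde g_y})>0$. Hence $w_2,\dots,w_m$, which lie in $\ker\varphi_{1,y}$, span a complement of $\phi_{\tilde g_y}$. Projecting them orthogonally to $V_{\tilde g_y}$ and orthonormalizing gives a map $D'\to\cF_m$. On $\partial D\times\{0\}$ we have $w_i=e_i$, so this map extends the given one.
\end{proof}

\begin{corollary}\label{cor:chambers}
The space of metrics on $M$ with invertible Yamabe operator is homotopy equivalent to
\[
\cG^0\ \sqcup\ \bigsqcup_{k\geq0}BO(k).
\]
In particular, two such metrics with $\lambda_1<0$ can be joined by a path of such metrics if and only if they have the same number of negative eigenvalues.
\end{corollary}

\begin{proof}
This space is the disjoint union of the open sets $\cG^0$ and $\cC_m$, $m\geq1$.
\end{proof}

\begin{corollary}\label{cor:bundles}
Consider a fibre bundle over a CW complex $B$ with fibre $M$ and structure group $\operatorname{Diff}(M)$. Let $W\to B$ be any real vector bundle of finite rank. Then there is a continuous family of metrics on the fibres whose Yamabe operators are invertible and whose negative eigenspaces form a bundle isomorphic to $\R\oplus W$.
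\end{corollary}

\begin{proof}
Let $m-1$ be the rank of $W$, and give $W$ a Euclidean structure. Consider the pairs consisting of a metric $g$ of class $\cC_m$ on the fibre over a point $p\in B$ and an isometry $W_p\to V_g$. They form a bundle over $B$ with weakly contractible fibre $\cF_m$. This bundle has a section.
\end{proof}

\begin{remark}
The spaces above are unions of conformal classes, so the same statements hold for conformal structures. Each conformal class with $\lambda_1<0$ contains a unique metric of scalar curvature $-n(n-1)$, and this metric depends continuously on the class. For it, $P_g=\Delta_g-\frac{n(n-2)}{4}$. Thus, for example, the metrics on $M$ with $R_g=-n(n-1)$ whose first nonzero Laplace eigenvalue exceeds $\frac{n(n-2)}4$ form a contractible space.
\end{remark}

\begin{remark}
There is no conflict with the $\hat A$-genus bound of \cite[Theorem~2.4]{BD}, which counts eigenvalues that are close to zero relative to the next one. Our construction gives no lower bound on $\lambda_1$.
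\end{remark}

\section{Open problems}\label{sec:open}

\subsection{Dimension three}
Both Lemma~\ref{lem:hardy} and \eqref{eq:slice} use that curves have codimension at least $3$, so the cancellation of the handles breaks down when $n=3$.

\begin{problem}
Does Theorem~\ref{thm:main} hold in dimension $3$?
\end{problem}

\subsection{The discriminant}
Theorem~\ref{thm:realization} only controls open conditions on the spectrum.

\begin{problem}
For $m\geq1$, is the closed set $\{\lambda_{m+1}(P_g)\geq0\}$ contractible? Is the set of metrics with exactly $m$ negative eigenvalues and a nullspace of dimension $l$ homotopy equivalent to $BO(m-1)\times BO(l)$?
\end{problem}

\subsection{Higher order operators}
The positivity of the first eigenfunction is essential in Section~\ref{sec:topology}, and it can fail for the GJMS operators of order at least $4$.

\begin{problem}
Determine the homotopy types of the analogues of $\cG^m$ and $\cC_m$ for these operators.
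\end{problem}

\end{document}
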